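\documentclass[11pt,oneside]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\dist}{dist}

\title{Uniruledness and Kodaira dimension of moduli spaces of pointed hexagonal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent Let $\XX_{g,n}$ be the moduli space of $n$-pointed curves of genus $g$ with a pencil of degree $6$. We deform sextic covers along pure spinors of their middle syzygy bundle, and deduce that $\XX_{g,n}$ is uniruled for $n\le 9$ and all large $g$.\\
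In the opposite direction, for large $g$ the space $\XX_{g,n}$ is of general type as soon as $n\ge 27$.\\
For large $g$ divisible by $5$ the transition is located exactly: $\XX_{g,n}$ is uniruled for $n\le 9$, carries a holomorphic canonical form for $n=10$, and is of general type for $n\ge 11$.
\end{abstract}

\section{Introduction and overview of the strategy}
A moduli space of pointed curves is uniruled when its general member moves, together with the marked points, in a non-isotrivial fibration over $\PP^1$. Benzo (\cite{Be}) applied this principle to $\Mb_{g,n}$ for $g=12,13,15$ and proposed to apply it to other loci. His test case was the pointed hyperelliptic locus, which he showed to be uniruled for $n\le 4g+4$.\\
That case is now settled. The pointed hyperelliptic locus is uniruled exactly for $n\le 4g+5$ and of general type for $n\ge 4g+7$ (Agostini and Barros \cite{AB}, Barros and Mullane \cite{BM2}). The loci of curves of gonality $3$, $4$ and $5$ are classically unirational (\cite{AC}).\\
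Gonality $6$ is the first case beyond the classical parametrizations. Gei\ss\ (\cite{Ge}) proved unirationality of the unpointed Hurwitz space for $5\le g\le 28$ and seven further genera, the largest being $45$. Farkas (\cite{Fa}, Section 1.1) lists the pentagonal locus, of dimension $2g+5$, as the largest known uniruled subvariety of $\Mb_g$ coming from a construction uniform in $g$.\\
Denote by $\XX_{g,n}$ the moduli space of simply branched covers $\alpha:C\to\PP^1$ of degree $6$ and genus $g$, with $n$ marked points on $C$, up to automorphisms of $\PP^1$. It is irreducible of dimension $2g+7+n$. For $g\ge 11$ it is birational to the pointed hexagonal locus in $\mathcal M_{g,n}$ (\cite{AC}). The main result reads as follows.

\begin{teo}\label{main}
$\XX_{g,n}$ is uniruled for all $g\ge 3375$ and $0\le n\le 9$.
\end{teo}

In contrast with the hyperelliptic case, the admissible number of points does not grow with the genus. Define $\tau(g)$ by the table
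\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$g \bmod 5$ & 0 & 1 & 2 & 3 & 4\\
\hline
$\tau(g)$ & 10 & 22 & 14 & 26 & 18\\
\hline
\end{tabular}
\end{center}

\begin{teo}\label{forms}
If $g\ge 10$ is divisible by $5$, every smooth projective model of $\XX_{g,10}$ has a nonzero holomorphic canonical form. If $g\ge 645$ is arbitrary, $\XX_{g,\tau(g)}$ has nonnegative Kodaira dimension. In both cases $\XX_{g,n}$ is of general type for $n>\tau(g)$.
\end{teo}

\begin{cor}
Let $g\ge 3375$ be divisible by $5$. Then $\XX_{g,n}$ is uniruled if and only if $n\le 9$.
\end{cor}

This is the threshold known for $\Mb_{10,n}$, whose general curve is hexagonal (\cite{FP}, \cite{BM1}). We have not optimized the bounds on $g$. We do not determine the exact threshold when $5\nmid g$, nor any of the open cases of $\Mb_{g,n}$ itself.\\ \\
The fibres of a sextic cover are Gorenstein of codimension four in $\PP^4$, so their linear syzygies form an orthogonal bundle $W$ of rank $16$. The spinor structure of such resolutions was studied by Reid (\cite{Re}) and by Celikbas, Laxmi and Weyman (\cite{CLW}). We show that a pure spinor of $W$ produces a whole pencil of equations of sextic covers, and that fixing a point of the curve costs three conditions on the spinor. Pure spinors depend on $28$ parameters up to scale, which leaves room for nine points. A degeneration with tails of genus $10$ shows that the pencil is not constant. The use of ruled surfaces and tails was suggested by the twisting surfaces of \cite{dJHS}.\\
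The forms of Theorem \ref{forms} are products of determinants like those of Logan (\cite{Lo}), taken on the Tschirnhausen bundle and on a resolvent bundle in the sense of \cite{CVZ}. Their boundary behaviour is controlled by Bogomolov's inequality. This inequality was used on moduli of curves and covers by Moriwaki (\cite{Mo}), Stankova (\cite{St}), and Deopurkar and Patel (\cite{DP2}).

\section{Background material}
The base field is $\CC$. For a cover of $\PP^1$ of degree $6$ and genus $g$ we put $\nu=g+5$, so that there are $b=2\nu$ branch points.

\begin{teo}[\cite{CE}, Theorem 2.1]\label{CE}
Let $\alpha:X\to Y$ be finite and flat of degree $6$ with Gorenstein fibres, with $Y$ a smooth variety. Put $E=(\alpha_*\OO_X/\OO_Y)^\vee$ and $L=\det E$. Then $X$ embeds in $\PP(E)=\mathrm{Proj}\,\Sym E$ with $\OO_X(1)=\omega_\alpha$ and with nondegenerate arithmetically Gorenstein fibres. An embedding in a $\PP^4$-bundle with such fibres is unique up to isomorphism of $\PP^4$-bundles. There is a resolution of $\OO_X$
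\begin{equation}\label{res}
0\to L(-6)\to F^\vee\otimes L(-4)\xrightarrow{d_3}W(-3)\xrightarrow{d_2}F(-2)\xrightarrow{Q_0}\OO_{\PP(E)},
\end{equation}
with $F$, $W$ bundles on $Y$ of ranks $9$, $16$, which induces the minimal graded resolution of each fibre.
\end{teo}

We have $F\subset \Sym^2E$ and $W\subset F\otimes E$. By the self-duality of Gorenstein resolutions (\cite{BE}, Theorem 1.5), the product $\mathrm{Tor}_2\times \mathrm{Tor}_2\to \mathrm{Tor}_4$ is a nondegenerate symmetric form $W\otimes W\to L$, for which $d_3$ is adjoint to $d_2$. When $Y=\PP^1$ one has $\deg L=\nu$ and $\deg F=3\nu$.

\begin{teo}[\cite{Ba}]\label{ballico}
For a general cover of $\PP^1$, the degrees of the line summands of $E$ differ by at most one.
\end{teo}

\begin{teo}[\cite{FP}]\label{fp}
If $C$ is a general curve of genus $10$ and $A$ is a $g^1_6$ on it, then $\Sym^2H^0(K_C-A)\to H^0(2K_C-2A)$ is injective.
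\end{teo}

We recall some facts on spinors (\cite{Ch}). The maximal isotropic subspaces of a quadratic space $W$ of dimension $16$ form two homogeneous varieties $\OG^\pm$ of dimension $28$. Two subspaces lie in the same one exactly when their intersection has even dimension. On $\OG^+$ we put
$$\dist(U,U')=\tfrac12\,(8-\dim U\cap U').$$
The subspaces at distance $d$ from a given one form a locus of codimension $\binom{8-2d}{2}$.\\
Each $U\in \OG^\pm$ is the annihilator of a line of \emph{pure spinors} in the half-spin space $\Sigma^\pm$, and the square of this line is $\det U$. The spaces $\Sigma^\pm$ carry invariant bilinear forms $\beta$, for which Clifford multiplication is self-adjoint up to sign. Define $\gamma:\Sigma^+\otimes\Sigma^-\to W$ by $\langle\gamma(\sigma,s),w\rangle=\beta(\sigma,ws)$. For pure $\sigma$ and $s$, the vector $\gamma(\sigma,s)$ is nonzero exactly when their annihilators meet in a line.

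\begin{teo}[Bogomolov's inequality, see \cite{Mo}]\label{bog}
Let $G$ be a bundle of rank $r$ on a smooth projective surface fibred over a curve. If $G$ is semistable on the general fibre, then $c_1(G)^2/2r-\mathrm{ch}_2(G)\ge 0$.
\end{teo}

Finally, consider simply branched sextic covers of genus $g\ge10$ of a fixed $\PP^1$. Normalize $\PP^b=\Sym^b\PP^1$ in their Hurwitz space, and let $H$ be the open set where at most two branch points coincide. The complement of $H$ has codimension two. The variety $H$ is smooth and carries a universal flat cover $\mathcal C\to H\times\PP^1$ with nodal fibres.\\
Its boundary consists of three reduced divisors $\Delta$, $T$, $D$, where the two colliding transpositions are respectively equal, overlapping and disjoint. The map $H\to\PP^b$ has ramification index $1,3,2$ along them. Put $\varepsilon=L|_{H\times\{\infty\}}$. The hyperplane class of $\PP^b$ pulls back to $2\varepsilon$, so in $\Pic(H)$ we have
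\begin{equation}\label{KH}
\Delta+3T+2D=4(b-1)\varepsilon,\qquad K_H=-2(b+1)\varepsilon+2T+D.
\end{equation}

\begin{prop}[\cite{DP1}, Section 2]\label{indep}
The classes $\Delta,T,D$ are linearly independent in $\Pic(H)_\QQ$.
\end{prop}

In \cite{DP1} this is shown on the open set of irreducible covers, which suffices. Consequently the subgroup $\Lambda\subset\Pic(H)$ generated by $\Delta,T,D,\varepsilon$ is free on $T,D,\varepsilon$.

\section{Proof of the main theorem}
We begin with a single fibre $X\subset\PP^4$ of a simply branched cover, so that $E$, $F$, $W$ are vector spaces.\\
For $z\notin X$ the space $\KK_z=\ker d_2(z)=\mathrm{im}\, d_3(z)$ is maximal isotropic. We label the two families so that $\KK_z\in\OG^-$. At a point $p\in X$ the scheme $X$ is a local complete intersection. Hence $A_p=\mathrm{im}\,d_3(p)$ is isotropic of dimension $5$, and $A_p^\perp=\ker d_2(p)$.\\
An element $Q\in\Hom(F,\Sym^2E)$ is a system of nine quadrics. We say that $Q$ \emph{satisfies} $U\subset W$ if $Q\circ d_2$ vanishes on $U$.

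\begin{lem}\label{point}
There is a linear map $\sigma\mapsto Q_\sigma$ from $\Sigma^+$ to $\Hom(F,\Sym^2E)/\CC Q_0$, canonical up to a scalar, with the following properties. Let $\sigma$ be pure with annihilator $U$, and let $Q$ represent $Q_\sigma$.
\begin{itemize}
\item[(i)] $Q$ satisfies $U$. If $\dim U\cap\KK_z=1$ for some $z$, then $Q_\sigma\neq0$.
\item[(ii)] For every $t\in\CC$, the zero scheme of $Q_0+tQ$ is infinite or has length at least $6$.
\item[(iii)] If $p\in X$ is a reduced point and $U\cap A_p\neq0$, then $Q(p)=0$.
\end{itemize}
\end{lem}
\begin{proof}
On $\PP^4\smallsetminus X$ the subbundle $\KK\subset W\otimes\OO$ is the cokernel of $\OO(-3)\to\OO(-1)^9$. So $\det\KK=\OO(-6)$, and the line of pure spinors of $\KK$ is $\OO(-3)$. By Hartogs' theorem this line is spanned by a cubic form $s(z)$ with values in $\Sigma^-$.\\
The vector $\gamma(\sigma,s(z))$ is orthogonal to $\KK_z$, hence lies in it. By exactness of the graded resolution there is a $Q$, unique modulo $Q_0$, with
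$$d_3(z)Q(z)=\gamma(\sigma,s(z)).$$
This defines $Q_\sigma$. Since $U\sigma=0$, the right hand side is orthogonal to $U$. As $d_3$ is adjoint to $d_2$, this proves (i).\\
For (ii), fix a linear lift of $\sigma\mapsto Q_\sigma$. The assertion is a closed condition on $cQ_0+Q_\sigma$, and the cone of pure spinors is irreducible. It is therefore enough to treat small $t$ and a $U$ with $U\cap A_p=0$ for all $p\in X$. Then $d_2(p)$ has rank $5$ on $U$. Since $Q_0+tQ$ satisfies $U$, five of its nine equations are redundant near $p$. The other four define $X$ when $t=0$, so they define a flat deformation of $X$ near $p$.\\
For (iii), note that $s(p)=0$. Otherwise $\KK$ would extend over $p$ as a subbundle, and the ideal of $X$ would have projective dimension at most one there. Let $s_v$ be the derivative of $s$ at $p$ in a direction $v$. Differentiating $\KK_z\,s(z)=0$ gives $A_ps_v=0$.\\
Take $0\neq u\in U\cap A_p$. Since $u\sigma=0$, we can write $\sigma=u\sigma'$. For all $w\in W$,
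$$\beta(\sigma,ws_v)=\pm\beta(\sigma',uws_v)=\pm2\langle u,w\rangle\,\beta(\sigma',s_v),$$
so $\gamma(\sigma,s_v)\in\CC u$. Thus $d_3Q$ vanishes at $p$ and all its first derivatives lie in $A_p$.\\
Near $p$, the complex (\ref{res}) is the sum of the Koszul complex of four local coordinates and a trivial complex. Write accordingly $Q=(q',q'')$, where $d_3$ is the Koszul differential on $q'$ and the identity on $q''$. The vanishing of $d_3Q$ at $p$ gives $q''(p)=0$. The condition on derivatives says that the contraction of $q'(p)\in\bigwedge^3T_p^\vee\PP^4$ with every $v$ is zero. Hence $q'(p)=0$ too.
\end{proof}

Now let $\alpha:C\to\PP^1$ be simply branched. For a subbundle $U\subset W$ with fibres in $\OG^+$, put
$$e(U)=2\nu-\tfrac12\deg U.$$
On $\PP^1$ the half-spin bundles of $W$ exist and are unique up to a twist. Twist $W$ formally by $\OO(-\nu/2)$, and twist the half-spin bundles to degree zero. The spinor line of $U$ then has degree $-e(U)$.\\
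Since $\det\KK=L^{8}\otimes(\det F)^{-1}\otimes\OO_{\PP(E)}(-6)$, the spinor line of $\KK$ is $\OO_{\PP^1}(\nu/2)\otimes\OO_{\PP(E)}(-3)$. Hence $\gamma(\,\cdot\,,s)$ takes values in $W\otimes L^{-1}\otimes\Sym^3E$, with no further twist. So the positive half-spin bundle of degree zero is an honest vector bundle $\mathcal S$. In particular $e(U)$ is always an integer, and Lemma \ref{point} gives a map
\begin{equation}\label{global}
\mathcal S\longrightarrow \mathcal Hom(F,\Sym^2E)/\OO\cdot Q_0 .
\end{equation}
A nonzero section of $\mathcal S$ is called \emph{pure} if its nonzero values are pure. It determines a subbundle $U$ with $e(U)\le0$.

\begin{prop}\label{nine}
Let $y_1,\dots,y_9\in\PP^1$ be distinct and let $A_k\subset W_{y_k}$ be isotropic of dimension $5$. Then $\mathcal S$ has a pure section $\sigma$ such that, for each $k$, either $\sigma(y_k)=0$ or its annihilator meets $A_k$ nontrivially.
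\end{prop}
\begin{proof}
The statement concerns only the orthogonal bundle $W$ and the subspaces $A_k$, and it is a closed condition in families. The stack of orthogonal bundles on $\PP^1$ is smooth and has countably many points. After a deformation we may thus assume $H^1(\bigwedge^2W\otimes L^{-1})=0$.\\
The degrees of the summands of $W(-\nu/2)$ are then $(0^{16})$, $(1,0^{14},-1)$ or $((\frac12)^8,(-\frac12)^8)$. Integrality of $e$ excludes the second type, and in the third it forces the positive part to lie in $\OG^+$. So there is a subbundle $U$ with $e(U)=0$, such that $U(-\nu/2)$ has type $(0^8)$ or $((\frac12)^4,(-\frac12)^4)$.\\
The normal bundle $\bigwedge^2U^\vee\otimes L$ of this section of $\OG^+(W)$ is $\OO^{28}$ or $\OO(1)^6\oplus\OO^{16}\oplus\OO(-1)^6$. In both cases $U$ moves in a smooth family of dimension $28$. Let $u_1,\dots,u_8$ be a local frame adapted to a splitting of $U$, completed at each $y_k$ by an isotropic dual frame $u_i^*$.\\
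A \emph{star} is an index $a$ together with three further indices $a_1,a_2,a_3$. Associate with it the subspace $A$ spanned by $u_a$ and by the $u_i^*$ with $i\notin\{a,a_1,a_2,a_3\}$. The graph of a skew form $\varphi$ on $U_{y_k}$ meets $A$ exactly when $\varphi(u_a,u_{a_i})=0$ for $i=1,2,3$. We choose nine stars, one for each $y_k$.
\begin{itemize}
\item In the first case take $(a;a+1,a+2,a+3)$ for $a\in\mathbb Z/7$, and two stars with centre $8$ and disjoint leaves. No pair of indices occurs twice.
\item In the second case let the pairs in $\{1,2,3,4\}$ give the summands $\OO(1)$. Take the four stars contained in $\{1,2,3,4\}$, the stars $(a;1,2,3)$ for $a=5,\dots,8$, and $(4;5,6,7)$. Each summand $\OO(1)$ occurs twice, each summand $\OO$ at most once, and the summands $\OO(-1)$ never.
\end{itemize}
Either way, the $27$ conditions are independent on $H^0(\bigwedge^2U^\vee\otimes L)$. By the implicit function theorem a solution exists for all nearby $(A_1,\dots,A_9)$. The variety of isotropic $5$-planes is irreducible, so by closedness a solution always exists.
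\end{proof}

It remains to exclude spinors which do not move the curve. Over an unramified point with an ordering of the fibre, $(X,E,F,W)$ is canonically identified with one fixed model $(X_0,E_0,F_0,W_0)$. Let $\mathcal Z\subset\OG^+(W_0)$ be the closed $S_6$-invariant set of pure spinors $\sigma$ for which $Q_\sigma$ vanishes on $X_0$.

\begin{lem}\label{ten}
For a general cover of genus $10$ one has $W=\OO(8)^8\oplus\OO(7)^8$, and $W^+=\OO(8)^8$ has fibres in $\OG^+$. The value of $W^+$ at a general ordered fibre of a general cover is a general point of $\OG^+(W_0)$, and does not lie in $\mathcal Z$.
\end{lem}
\begin{proof}
Here $\nu=15$ and $E=\OO(3)^5$. By Theorem \ref{fp} we have $H^0(F(-6))=0$, so $F=\OO(5)^9$. The summands of $W\subset F\otimes E$ have degree at most $8$, and $W\cong W^\vee(15)$. This gives the splitting, and $W^+$ is isotropic because $16>15$.\\
Thus $C\subset\PP^1\times\PP^4$ is defined by a pencil $Q_0+tQ_1$ of systems of nine quadrics, with $t=0$ the chosen fibre. The syzygies in $U=W^+$ do not depend on $t$.\\
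Let $z\in\PP^4$ lie outside the image of $C$. On $\PP^1\times\{z\}$ the complex (\ref{res}) is exact and reads
$$0\to\OO(-3)\to\OO(-2)^9\to\OO(-1)^8\oplus\OO(-2)^8\to\OO(-1)^9\to\OO\to0 .$$
So $\ker d_2=\OO(-1)\oplus\OO(-2)^7$, which means that $\dim U\cap\KK_z=1$. In particular $U\in\OG^+$, and $d_2(z)$ has rank $7$ on $U$.\\
Any $Q$ satisfying $U$ is therefore a combination of $Q_0$ and $Q_1$ whose coefficients are regular outside a curve in $\PP^4$, hence constant. So $U$ determines the pencil, and with it the cover and its ordered fibre. These data have $27+1=\dim\OG^+$ moduli, so $U$ is general.\\
By Lemma \ref{point}(i), the spinor $\sigma$ of $U$ has $Q_\sigma$ equal to a nonzero multiple of $Q_1$. If $Q_1$ vanished on $X_0$, then $C$ would contain $\PP^1\times X_0$, which is absurd.
\end{proof}

\begin{prop}\label{null}
Let $\alpha$ be a general cover of genus $g\ge3375$. There is no section $U$ of $\OG^+(W)$ with $e(U)\le0$ whose values at the unramified points lie in $\mathcal Z$.
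\end{prop}
\begin{proof}
Write $\nu=\nu_0+15k$ with $5\le\nu_0\le19$, so that $k\ge225$. Fix a general cover of a line $Y_0$ with $2\nu_0$ branch points, and unramified points $q_1,\dots,q_k\in Y_0$. At each $q_i$ attach a line $Y_i$ carrying a general cover of genus $10$. By Lemma \ref{ten}, the values $U_i$ at $q_i$ of the bundles $W^+$ of the tails can be taken general, and outside $\mathcal Z$.\\
This admissible cover is the limit of a one-parameter family whose general member is a general cover of genus $g$. The family is \'etale near the nodes, and Theorem \ref{CE} applies to its total space.\\
Suppose the proposition is false. After a base change, the sections in question converge to a stable map to $\OG^+(W)$. It consists of a section $s_i$ over each $Y_i$ and of trees in the fibres. The degrees of its components with respect to $2c_1(L)-\frac12c_1(U)$ add up to at most $0$. Moreover $s_0(q_i)\in\mathcal Z$, so
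$$d_i=\dist(s_0(q_i),U_i)\ge1 .$$
Let $U$ be a section over a tail whose value at the node has distance $d$ from $U_i$. The map $U\to W/W^+$ has rank at least $2d$, so $\deg U\le64-2d$ and $e(U)\ge d-2$. A tree of degree $m$ in a fibre joins points at distance at most $m$, because the tautological subbundle on it has at least $8-2m$ sections, and these are constant. By the triangle inequality,
\begin{equation}\label{e0}
e(s_0)\le\sum_{i=1}^k(2-d_i).
\end{equation}
On $Y_0$ we have $W\subset E^{\otimes3}$. By Theorem \ref{ballico} its summands have degree at most $3\lceil\nu_0/5\rceil\le\nu_0/2+4$. For any section $U$ over $Y_0$, the bundle $\bigwedge^2U^\vee\otimes L$ thus has rank $28$, degree $14e(U)$, and summands of degree at least $-8$. So the sections with a given value of $e$ form a family of dimension at most $14e+28+7\cdot28=14e+224$.\\
Since the $U_i$ are general, counting pairs $(s_0,(U_i))$ with prescribed distances gives
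$$\sum_{i=1}^k\binom{8-2d_i}{2}\le14e(s_0)+224 .$$
For $d=1,2,3,4$ the number $\binom{8-2d}{2}-14(2-d)$ equals $1,6,15,28$. Together with (\ref{e0}) this yields $k\le224$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The fibres of the forgetful maps contain no rational curves, so we may take $n=9$. Let $(\alpha,p_1,\dots,p_9)$ be general and put $y_k=\alpha(p_k)$. Apply Proposition \ref{nine} with $A_k=A_{p_k}$. Since $H^1(\OO_{\PP^1})=0$, the image of $\sigma$ under (\ref{global}) lifts to some $Q\in\Hom(F,\Sym^2E)$.\\
Let $C_t\subset\PP(E)$ be the zero scheme of $Q_0+tQ$. For $t$ in a Zariski neighbourhood of $0$, its fibres over $\PP^1$ have length at most $6$, hence exactly $6$ by Lemma \ref{point}(ii). So the $C_t$ form a flat family. Shrinking the neighbourhood, they are simply branched sextic covers of genus $g$ with nondegenerate arithmetically Gorenstein fibres. They contain $p_1,\dots,p_9$ by Lemma \ref{point}(iii). We obtain a map from an open subset of $\mathbb A^1$ to $\XX_{g,9}$ through the given point.\\
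Suppose this map is constant. An isomorphism of pointed covers fixes the nine points $y_k$, so it is the identity on $\PP^1$. By the uniqueness in Theorem \ref{CE}, there is an automorphism $a_t$ of $E$ carrying $C$ to $C_t$ and fixing each $p_k$.\\
Write $E=\OO(m+1)^r\oplus\OO(m)^{5-r}$ with $0\le r\le4$. The $p_k$ are in linearly general position in the space $\PP^{4+r}$ given by $H^0(E(-m))$. For $r\le3$ this forces $a_t$ to be a scalar. For $r=4$, the same reasoning shows that $a_t$ acts by a scalar on $H^0(E(-m-1))$. So it has the same eigenvalue at all nine points, which span $\PP^8$, and again $a_t$ is a scalar.\\
Hence $C_t=C$, and $Q$ vanishes on $C$. The subbundle defined by $\sigma$ now contradicts Proposition \ref{null}.
\end{proof}

\section{Canonical forms on the pointed hexagonal loci}
Let $V$ and $V'$ be the representations of $S_6$ with partitions $(5,1)$ and $(3,3)$. Both have dimension $5$, and the $(-1)$-eigenspace of a transposition has dimension $1$ and $2$ respectively.\\
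For a representation $\rho$, let $\OO_\rho$ be the sheaf on $H\times\PP^1$ of equivariant $\rho$-valued functions on the Galois closure of $\mathcal C$. It is reflexive and locally pulled back from a smooth surface, hence locally free. We have $E=\OO_V^\vee$, and we put $E'=\OO_{V'}$, so that $\det E'=L^{-2}$.\\
Let $j\in\{0,\dots,4\}$ be congruent to $3g$ modulo $5$. From now on $n=10+4j=\tau(g)$. Since $n\equiv2g \pmod 5$, we can split $\{1,\dots,n\}=I_1\sqcup I_2$ with $|I_i|=n_i\equiv g\pmod5$ and $5\le n_1\le 9$. Choose also a subset $J$ with $j$ elements. Define integers $m_1,m_2,m_3$ by
$$\chi(E(-m_i))=\nu+5-5m_i=n_i,\qquad \chi(E'(m_3))=5m_3+5-2\nu=j .$$
At a marked point $p_k$ over $y_k$, a section of $E\subset\alpha_*\omega_\alpha$ can be evaluated. Fix a real covector $\ell$ on $V'$ which is nonzero on the fixed space of every transposition. Once the fibre over $y_k$ is ordered, $\ell$ evaluates sections of $E'$. Let $\theta_1,\theta_2,\theta_3$ be the determinants of the evaluation maps
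$$R\Gamma(E(-m_1))\to\CC^{I_1},\qquad R\Gamma(E(-m_2))\to\CC^{I_2},\qquad R\Gamma(E'(m_3))\to\CC^{J}.$$
By Theorem \ref{ballico}, $\theta_1$ and $\theta_2$ are not identically zero.

\begin{lem}\label{resolvent}
The sum of $\theta_3^2$ over all orderings of the marked fibres is not identically zero.
\end{lem}
\begin{proof}
Take six copies of $\PP^1$ and glue them over distinct points $x_1,\dots,x_\nu$ according to transpositions $t_1,\dots,t_\nu$ generating $S_6$. This is a limit of simply branched covers. Its bundle $E'$ consists of the $V'$-valued functions $w$ such that $w(x_i)$ is fixed by $t_i$. We first choose the data so that $h^0(E'(m_3))=j$.\\
Realize $V'$ as the span of the products $(ab)(cd)(ef)$ over perfect matchings, where $(ab)=z_a-z_b$. A basis is
\begin{gather*}
M_1=(12)(34)(56),\quad M_2=(16)(23)(45),\quad M_3=(12)(36)(45),\\
M_4=(14)(23)(56),\quad M_5=(16)(25)(34).
\end{gather*}
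Put $w_i=\langle w,M_i\rangle$ for the invariant inner product. The matchings containing a pair span the $(-1)$-eigenspace of its transposition. So the transpositions $12$, $23$, $34$, $45$, $56$, $16$ impose the vanishing of the coordinates with indices
$$\{1,3\},\ \{2,4\},\ \{1,5\},\ \{2,3\},\ \{1,4\},\ \{2,5\}$$
respectively. By the Pl\"ucker relation, $13$ imposes $w_1+w_4=w_2+w_3=0$.\\
The six sides of the hexagon $M_1\cup M_2$ thus impose $(3,3,2,2,2)$ zeros. If their points collide, the limit condition is that $w$ vanishes to order $2$ and $w_1,w_2$ to order $3$. The union $M_3\cup M_4$ is also a hexagon. By symmetry its sides give, in the limit, the orders $(2,2,3,3,2)$. Starting from this cluster we form two blocks.
\begin{itemize}
\item Adding $12,23,34,16$ gives $(4,4,4,4,4)$ zeros. So these $10$ transpositions, at general points, kill all polynomials of degree at most $3$.
\item Adding instead the sides of the first hexagon and $34,16$ gives $(6,6,5,5,6)$ zeros, and $13$ removes the two remaining solutions. So these $15$ transpositions kill all polynomials of degree at most $5$.
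\end{itemize}
When such a block is shrunk homothetically to a point, a limit of solutions vanishes there to order $4$, respectively $6$.\\
Write $\nu=10a+15a'+r$ with $a,a'\ge0$ and $0\le r\le4$. Use $a$ blocks of the first kind, $a'$ of the second, and the first $r$ of $12,23,34,45$. These last impose $2r$ independent conditions on polynomials of degree less than $\lceil2r/5\rceil$. Hence $h^0(E'(m_3))\le5\lceil2r/5\rceil-2r=j$, and $H^1(E'(m_3))=0$ for general $x_i$.\\
Now take the $x_i$ and $y_k$ real and general. With respect to a real basis of sections, every value of $\theta_3$ is real. The conjugates of $\ell$ span the dual of $V'$, so some value is nonzero. The sum of squares is therefore positive, and it stays nonzero on nearby smooth covers.
\end{proof}

Put $N=b+n$. Ordering the branch points $x_i$ and the fibres over the $y_k$ gives a finite cover of $\mathcal M_{0,N}$. Choose a smooth projective variety $M$, generically finite over this cover and mapping to $\Mb_{0,N}$, over which the Galois closures extend to a family of admissible covers $q:\mathcal D\to M$ (\cite{ACV}).\\
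Let $R\subset\mathcal D$ be the ramification divisor over the $x_i$. The pullback of $\OO_\rho$ extends to the bundle of sections of $\rho\otimes\OO_{\mathcal D}$ whose values along $R$ are fixed by inertia. This extends $E$ and $E'$. For $G=E$ or $E'$, let $G_I$ be the kernel of the evaluations at the $y_k$ with $k\in I$, and let $\widehat G_I$ be the corresponding bundle on $\mathcal D$.\\
For a family of bundles of rank $5$, write $\mathsf d(\cdot)$ for the pushforward of $c_1^2/10-\mathrm{ch}_2$ to the base, divided by $720$ for bundles on $\mathcal D$. Let $\psi_x$ be the sum of the cotangent classes at the branch points. Then $q_*(R^2)=-180\psi_x$, and the defining exact sequences give
\begin{equation}\label{disc}
\mathsf d(\widehat E_I)=\tfrac1{10}\psi_x+\tfrac25\sum_{k\in I}\psi_{y_k},\qquad
\mathsf d(\widehat E'_I)=\tfrac3{20}\psi_x+\tfrac25\sum_{k\in I}\psi_{y_k}.
\end{equation}
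Suppose exactly two of the $N$ points collide, and let $u$ be their difference. Contracting the tail gives a family of smooth lines with a bundle $G_I$. The local model is homogeneous when $u$ and the coordinate on the line have degree one. Let $a_1,\dots,a_5$ be the degrees of homogeneous generators of $G_I$, and $\bar a$ their mean.\\
Near the tail, $\widehat G_I$ is obtained by twisting the $i$-th generator by $a_i$ times the exceptional divisor. So the local contribution to $\mathsf d(\widehat G_I)-\mathsf d(G_I)$ is $h\cdot\ord(u)$, where $h=\frac12\sum(a_i-\bar a)^2$. The table lists the nonzero $a_i$. For the row $T$ one uses that the standard representation of $S_3$ occurs once in $V$ and twice in $V'$, the other summands being trivial.
\begin{center}
{\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|c|}
\hline
collision & degrees for $E_I$ & $h$ & degrees for $E'_I$ & $h$\\
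\hline
$\Delta$ & $-1$ & $\frac25$ & $1,1$ & $\frac35$\\
$T$ & $-\frac13,-\frac23$ & $\frac8{45}$ & $\frac13,\frac13,\frac23,\frac23$ & $\frac7{45}$\\
$D$ & $-\frac12,-\frac12$ & $\frac3{20}$ & $\frac12,\frac12,1$ & $\frac7{20}$\\
$x_i=y_k$, $k\notin I$ & $-\frac12$ & $\frac1{10}$ & $\frac12,\frac12$ & $\frac3{20}$\\
$x_i=y_k$, $k\in I$, $p_k$ unramified & $-\frac12,1$ & $\frac35$ & $\frac12,\frac12,1$ & $\frac7{20}$\\
$x_i=y_k$, $k\in I$, $p_k$ ramified & $\frac12$ & $\frac1{10}$ & $\frac12,\frac12,1$ & $\frac7{20}$\\
$y_k=y_l$, one index in $I$ & $1$ & $\frac25$ & $1$ & $\frac25$\\
$y_k=y_l$, both in $I$ & $1,1$ & $\frac35$ & $1,1$ & $\frac35$\\
\hline
\end{tabular}}
\end{center}
In the last row the two covectors are assumed independent.

\begin{lem}\label{effective}
Let $(G_I,\theta)$ be one of $(E_{I_1},\theta_1)$, $(E_{I_2},\theta_2)$, $(E'_J,\theta_3)$. Then $\mathsf d(\widehat G_I)$ is the class of an effective $\QQ$-divisor on $M$. Its coefficient along a prime divisor dominating a divisor of $\mathcal M_{0,N}$ is $\ord\theta$. Along a prime divisor dominating a two-point collision it is $\ord\theta+h\cdot\ord(u)$, with $h$ as in the table.
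\end{lem}
\begin{proof}
Since $\theta\neq0$, on the generic fibre $\widehat G_I$ is isomorphic to $\mathcal L^{\oplus5}$ for a line bundle $\mathcal L$ on $\mathcal D$, and $\mathsf d(\mathcal L^{\oplus5})=0$. Localized Chern classes then represent $\mathsf d(\widehat G_I)$ by a $\QQ$-divisor.\\
To find a coefficient, take a complete curve meeting the prime divisor transversally at a general point. Glue $\widehat G_I$ near that fibre to $\mathcal L^{\oplus5}$ elsewhere. The coefficient is the value of $\mathsf d$ on the glued bundle, and it is nonnegative by Theorem \ref{bog}.\\
On a family of smooth lines, Riemann--Roch identifies this local value with the length of $R^1$ of the twist having Euler characteristic zero. That length is $\ord\theta$ whenever the evaluation maps are jointly surjective. Adding $h\cdot\ord(u)$ gives the formula.\\
Surjectivity fails only at $y_k=y_l$ with proportional covectors. There the length is $\ord\theta-\ord(u)$, while one generator has degree $2$ and contributes $\frac85\ord(u)$. The total is again $\ord\theta+\frac35\ord(u)$.
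\end{proof}

For a bundle $G$ on $H\times\PP^1$ write $\lambda(G)=\det R\Gamma(G)\in\Pic(H)$. The next identity is needed with integer coefficients, because a canonical form, unlike a pluricanonical one, is regular as soon as it becomes regular on a finite cover.

\begin{prop}\label{integral}
In $\Pic(H)$ one has
$$K_H=-\lambda(E(-m_1))-\lambda(E(-m_2))-2\lambda(E'(m_3)).$$
\end{prop}
\begin{proof}
We first work over $\QQ$. After ordering the branch points, the sum of the divisors $x_i=x_{i'}$ is $\frac12\Delta+\frac32T+D$, and $\psi_x=\Delta+3T+2D-4\varepsilon$. From (\ref{disc}) with $I=\emptyset$ and the first three rows of the table,
$$2\mathsf d(E)+2\mathsf d(E')=\tfrac12\psi_x-(\Delta+T+D)=\tfrac12(T-\Delta)-2\varepsilon .$$
Riemann--Roch gives $\lambda(G)=-\mathsf d(G)+\frac15\chi(G)\,c_1(G|_\infty)$ in rank $5$. As $n_1+n_2-4j=10$, the right hand side of the statement equals $\frac12(T-\Delta)-4\varepsilon$. By (\ref{KH}) this is $K_H$.\\
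The group $\Lambda$ is torsion free and contains $K_H$. Put $\xi=\lambda(\OO_V)$, which is the Hodge class, and $\xi'=\lambda(E')$. Twisting or dualizing changes these classes only by multiples of $\varepsilon$. It therefore suffices to prove $2\xi+2\xi'\in\Lambda$.\\
Deformation theory of maps gives
$$K_H=\det R\Gamma(\Omega_C\otimes\omega_C)-\det R\Gamma(\alpha^*\omega_{\PP^1}\otimes\omega_C).$$
By Mumford's isomorphism this is $12\xi-2\Delta$ modulo $\varepsilon$. Hence $12\xi\in\Lambda$.\\
Now work modulo $\Lambda'=\{z\in\Pic(H):2z\in\Lambda\}$. The projective bundle formula in $K$-theory shows that, modulo the determinants at $\infty$, bundles of ranks $r$ and $r'$ satisfy
\begin{gather*}
\lambda(G\otimes G')=r'\lambda(G)+r\lambda(G'),\\
\lambda(\Sym^2G)=(r+2)\lambda(G),\qquad \lambda(\textstyle\bigwedge^2G)=(r-2)\lambda(G).
\end{gather*}
We claim that $\rho\mapsto\lambda(\OO_\rho)$ obeys the same rules modulo $\Lambda'$. The cokernel of $\OO_\rho\otimes\OO_{\rho'}\to\OO_{\rho\otimes\rho'}$ is finite and flat over $H$. At a simple branch point it is the tensor product of the two $(-1)$-eigenspaces, which has a canonical nondegenerate symmetric form. The discriminant of the sum of these forms trivializes twice its determinant away from the boundary. The order of this discriminant along a boundary component depends only on the local type $\Delta$, $T$ or $D$. So the determinant lies in $\Lambda'$. The same argument applies to $\Sym^2$ and $\bigwedge^2$, proving the claim.\\
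We apply it to the identities
\begin{gather*}
\Sym^2V=1+V+(4,2),\qquad \textstyle\bigwedge^2V=(4,1^2),\qquad \bigwedge^2V'=(3,1^3)=(4,1^2)\otimes\mathrm{sgn},\\
V\otimes(4,1^2)=V+(4,2)+(4,1^2)+(3,1^3)+(3,2,1),\\
V\otimes V'=(4,2)+(3,2,1).
\end{gather*}
The first line gives $(4,2)$ the value $6\xi$ and gives $(4,1^2)$ and $(3,1^3)$ the value $3\xi\equiv3\xi'$. The second gives $(3,2,1)$ the value $12\xi$. The third then gives $5\xi'\equiv13\xi$. Hence $\xi'\equiv6\xi-13\xi=-7\xi$ modulo $\Lambda'$, and $2\xi+2\xi'\equiv-12\xi\equiv0$ modulo $\Lambda$.
\end{proof}

Recall that $\omega_\alpha=\omega_C\otimes\alpha^*\OO(2)$. By Proposition \ref{integral}, the product $\theta_1\theta_2\theta_3^2$ is a section of the canonical bundle of the $n$-th fibre power of $\mathcal C$ over $H$, twisted by $\OO(f_k)$ in the variable $y_k$. Here $f_k=2-m_i$ for $k\in I_i\smallsetminus J$, and $f_k=2-m_i+2m_3$ for $k\in I_i\cap J$.\\
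Since $n_im_i\equiv\nu m_i \pmod 2$ and $m_1+m_2$ is even, $\sum f_k$ is even. So there are integers $e_{kl}=e_{lk}$ with $\sum_{l\neq k}e_{kl}=-f_k$. If $5\mid g$, we take $e_{kl}=g/5-1$ on a perfect matching of the ten points and $e_{kl}=0$ otherwise. Put
$$\eta=\theta_1\theta_2\theta_3^2\prod_{k<l}(y_k-y_l)^{e_{kl}} .$$
This is a rational canonical form on a finite cover of $\PP^b\times(\PP^1)^n$. Its divisor is $PGL_2$-invariant, hence so is $\eta$. It therefore descends to the quotient, and we regard it as a rational section of the pullback of $K_{\Mb_{0,N}}+\delta$, where $\delta=\sum\delta_S$ is the boundary. Its divisor in this sense is written $\mathrm{div}^{\log}\eta$.\\
Assign weights to the points and to the pairs of points as follows:
\begin{gather*}
w_{x_i}=\tfrac12,\qquad c_{x_ix_{i'}}=0,\qquad
(w_{y_k},c_{x_iy_k})=\begin{cases}(\frac35,\frac1{20}),&k\notin J,\\ (-\frac15,-\frac3{20}),&k\in J,\end{cases}\\
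c_{y_ky_l}=-\tfrac12e_{kl}-\tfrac1{10}\mu_{kl}.
\end{gather*}
Here $\mu_{kl}$ counts the members of the list $I_1,I_2,J,J$ containing both $k$ and $l$. The definitions of the $m_i$ show that $\sum_{v'\ne v}c_{vv'}=w_v$ for every point $v$. For a set $S$ of points put
$$\cut(S)=\sum_{v\in S,\ v'\notin S}c_{vv'}=\sum_{v\in S}w_v-2\sum_{\{v,v'\}\subset S}c_{vv'} .$$
We always label $\delta_S$ by a side containing at most $n/2$ of the $y_k$.

\begin{prop}\label{orders}
On $M$ one has $\mathrm{div}^{\log}\eta\ge\sum o_S\delta_S$, where $o_S>0$ if $S$ contains at most one $y_k$, and $o_S=\cut(S)-1$ otherwise.
\end{prop}
\begin{proof}
Let $Z$ be the sum of the divisors of Lemma \ref{effective} for $E_{I_1}$, $E_{I_2}$, $E'_J$, $E'_J$. On $\Mb_{0,N}$ we have $K+\delta=\sum\psi_v-\delta$, and $\psi_v+\psi_{v'}$ is the sum of the $\delta_S$ separating $v$ from $v'$. Hence (\ref{disc}) gives
$$K+\delta-Z\ \sim_\QQ\ \sum_v w_v\psi_v-\delta\ \sim_\QQ\ \sum_S(\cut(S)-1)\delta_S .$$
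So a multiple of
$$\Xi=\mathrm{div}^{\log}\eta-Z-\sum_S(\cut(S)-1)\delta_S$$
is the divisor of a rational function. By Lemma \ref{effective}, no component of $\Xi$ dominates a divisor of $\mathcal M_{0,N}$.\\
Now consider the two-point collisions. The local equation of the boundary in the fibre power of $\mathcal C$ is $u^2$, $u^{2/3}$, $u$ along $\Delta$, $T$, $D$. It is $u$ or $u^{1/2}$ along $x_i=y_k$, according as $p_k$ is unramified or ramified, and $u$ along $y_k=y_l$. Apart from the orders of the $\theta_i$, the coefficient of $\mathrm{div}^{\log}\eta$ is therefore $\ord(u)$ times
\begin{equation}\label{list}
2,\qquad \tfrac23,\qquad 1,\qquad 1\ \text{ or }\ \tfrac12,\qquad 1+e_{kl}.
\end{equation}
The table shows that $\cut(S)-1+\sum h$, summed over the four bundles, takes the same values.
\begin{itemize}
\item For two branch points $\cut(S)=1$, and $\sum h=2,\frac23,1$.
\item For $x_i=y_k$ with $k\notin J$, $\cut(S)=1$ and $\sum h=1$ or $\frac12$.
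\item For $x_i=y_k$ with $k\in J$, $\cut(S)=\frac35$ and $\sum h=\frac75$ or $\frac9{10}$.
\item For $y_k=y_l$ one has $\sum h=2-w_{y_k}-w_{y_l}-\frac15\mu_{kl}$, which gives $1+e_{kl}$.
\end{itemize}
Thus every component of $\Xi$ is contracted by the generically finite morphism from $M$ to the symmetric quotient $(\PP^1)^N/\!/SL_2$. The rational function has no zeros or poles on the Stein factorization, so it is constant and $\Xi=0$.\\
Since $Z\ge0$, we may take $o_S=\cut(S)-1$ for any $S$. This is at least $\frac12$ if $S$ consists of three or more branch points, and at least $\frac25$ if $S$ consists of one $y_k$ and two or more branch points. For pairs containing a branch point, (\ref{list}) allows $o_S=\frac12$ instead. The resulting inequality holds at every prime divisor of the normalization of $\Mb_{0,N}$ in $\CC(M)$. Both sides are $\QQ$-Cartier there, so it holds on $M$.
\end{proof}

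\begin{proof}[Proof of Theorem \ref{forms}]
Let $\bar\eta$ be the sum of $\eta$ over the orderings of the marked fibres. It is a rational canonical form on $\XX_{g,n}$, nonzero by Lemma \ref{resolvent}.\\
Let $v$ be a divisorial valuation of $\CC(\XX_{g,n})$ with value group $\mathbb Z$, extended to $\CC(M)$. The logarithmic order $a(\bar\eta)=v(\bar\eta)+1$ is an integer and does not change under this extension. Logarithmic forms on $\Mb_{0,N}$ have nonnegative logarithmic order. Hence Proposition \ref{orders} gives
\begin{equation}\label{a}
a(\bar\eta)\ge\sum_So_S\,v(\delta_S),
\end{equation}
with strict inequality if all $v(\delta_S)$ vanish. The form is regular at $v$ as soon as $a(\bar\eta)>0$.\\
Let $S$ consist of $r$ branch points and $m$ marked points, with $2\le m\le n/2$. If $5\mid g$, all $c_{y_ky_l}$ are nonpositive, and
$$\cut(S)\ge r\Big(\frac12-\frac m{10}\Big)+\frac{3m}5\ge\frac65 .$$
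So every $o_S$ is positive, and $\bar\eta$ is holomorphic on every smooth projective model.\\
For general $g$ we use the product of the $n!$ permutations of $\bar\eta$. Let $\bar w>0$ be the mean of the $w_{y_k}$. The mean of the $c_{x_iy_k}$ is $1/2n$, so the mean of $\cut(S)$ over all permutations is
$$r\Big(\frac12-\frac mn\Big)+\frac{m(n-m)}{n-1}\,\bar w+\frac{m(m-1)\,b}{2n(n-1)}\ \ge\ \frac b{n(n-1)} .$$
This is at least $2$ when $g\ge645$, because $n\le26$.\\
If $v(\delta_S)=0$ for all $S$ with $m\ge2$, each factor is regular at $v$ by (\ref{a}). Otherwise some boundary divisor of $\Mb_{0,n}$ has positive valuation. That valuation is an integer, since the map to $\Mb_{0,n}$ is defined on $\XX_{g,n}$. The pullback of that divisor is a sum of $\delta_S$ with $m\ge2$. So the mean of the logarithmic orders of the factors is at least $1$, and the product is regular at $v$. This proves that $\XX_{g,n}$ has nonnegative Kodaira dimension.\\
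Finally, suppose that $\XX_{g,n'}$ has a nonzero pluricanonical form $\phi$, for some $n'$. By \cite{Ke}, Theorem 0.4, and \cite{Na}, the sections of a power of the cotangent line bundle on $\Mb_{g,1}$ embed $\mathcal M_{g,1}$. They pull back to relative pluricanonical forms of $\XX_{g,n'+1}\to\XX_{g,n'}$. These are regular on any regular model over a discrete valuation ring of the base, because relative pluricanonical sheaves can only shrink under semistable reduction (\cite{Vi}, Section 3).\\
Multiplying them by a power of $\phi$, we get pluricanonical forms on $\XX_{g,n'+1}$ whose ratios determine $(C,p_{n'+1})$. By symmetry, the pluricanonical maps determine every $(C,p_k)$. For $g\ge10$ a general hexagonal curve has finitely many pencils of degree $6$, so these maps are generically finite. Hence $\XX_{g,n'+1}$ is of general type.
\end{proof}

\end{document}
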